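# Compact Clifford–Klein forms of tangential space forms: an elementary proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kobayashi and Yoshino proved that the tangential space form of signature $(p,q)$ has a compact quotient exactly when $p<\rho(q)$, where $\rho$ is the Hurwitz–Radon function. Their proof uses the structure of discrete groups of Euclidean motions and Adams' theorem on vector fields on spheres. We give a proof that needs neither. The first is replaced by differentiating a Lipschitz map, and the second by counting the positive eigenvalues of a symmetric matrix. We also verify directly the two existence results of their paper, for the space form of signature $(7,8)$ and for the complex spheres of dimension $1$, $3$ and $7$.

## 1 Introduction

A *compact Clifford–Klein form* of a homogeneous space $G/H$ is a compact quotient $\Gamma\backslash G/H$, where $\Gamma$ is a discrete subgroup of $G$ acting freely and properly discontinuously. The background of this article is the following question.

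**Problem A.** Determine the symmetric spaces that have a compact Clifford–Klein form.

Borel [Bo63] settled the Riemannian case. The non-Riemannian case, taken up systematically by Kobayashi [Ko89], is still open. Kobayashi and Yoshino [KY05] solved it for the tangential analogues of space forms, whose definition is recalled in Section 2.1. For a positive integer $q$, put $\rho(q)=8\alpha+2^\beta$, where $2^{4\alpha+\beta}$ is the largest power of $2$ dividing $q$ and $0\le\beta\le3$. Put $\rho(0)=\infty$.

**Theorem 1.1.1** ([KY05, Theorem 1.1.6]; see Sections 2 and 3). *Let $p,q\ge0$. The inequality $p<\rho(q)$ is necessary and sufficient for the existence of a compact Clifford–Klein form of the tangential symmetric space of $O(p+1,q)/O(p,q)$.*

Two existence results for semisimple symmetric spaces accompany it.

**Theorem 1.1.2** ([KY05, Theorem 1.1.5]; see Section 4). *The space $O(8,8)/O(7,8)$ has a compact Clifford–Klein form. Hence some compact complete pseudo-Riemannian manifold of signature $(7,8)$ has constant curvature $+1$.*

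**Theorem 1.1.3** ([KY05, Theorems 1.1.3 and 2.4.1]; see Section 4). *For $n=1,3,7$, the complex sphere $SO(n+1,\mathbb C)/SO(n,\mathbb C)$ has a compact Clifford–Klein form.*

The proof of Theorem 1.1.1 in [KY05] has two substantial parts. First, a Bieberbach-type theorem, deduced from work of Auslander and Wang, replaces $\Gamma$ by a vector group, and a properness criterion turns this group into a nonsingular bilinear map. Second, Adams' theorem [Ad62] bounds the size of such a map. Later work [To21], [KMT26] takes the theorem from [KY05]. Kassel, Morita and Tholozan [KMT26] prove that the same inequality is necessary for $O(p+1,q)/O(p,q)$ itself, again by way of Adams' theorem.

Our proof of Theorem 1.1.1 quotes two results: Rademacher's theorem on Lipschitz maps, and the algebraic theorem of Hurwitz and Radon on sums of squares. It uses no structure theory of discrete groups and no algebraic topology. The bound on nonsingular bilinear maps, due in this form to Adams, Lax and Phillips [ALP65], is proved in Section 3 by finite-dimensional linear algebra. A reader willing to quote that bound needs only Section 2.

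The tools come from elsewhere. Rescaling a quasi-isometry and differentiating the limit is a standard device, used notably by Pansu [Pa89]. The homotopy in Section 3 is a form of Atiyah's rotation trick [At68], applied to a finite model of the operator of Witten [Wt82] and Higson–Kasparov–Trout [HKT98]. The role of Clifford modules goes back to [ABS64]. Reading an index from the signature of a matrix built from almost commuting matrices is an idea of Choi [Ch88], developed in [HL09] and [LS17]. The closest argument we know is Willett's proof of Bott periodicity by almost commuting matrices and the rotation trick [Wi19]. We are not aware of an earlier proof of the Hurwitz–Radon bound along these lines.

The article is arranged as follows. Section 2 reduces Theorem 1.1.1 to a statement about matrices, which Section 3 proves. Section 4 treats Theorems 1.1.2 and 1.1.3. The spin groups used there are those of [KY05], and their transitivity is known (see [KMT26] for the history). We only shorten the verification, avoiding the classification of indefinite Clifford algebras and the criteria for properness and cocompactness.

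## 2 Tangential space form problem

This section proves Theorem 1.1.1, apart from the matrix statement left to Section 3.

### 2.1 Notation and setting

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and ${}^tX$ for the transpose. Let $e_0,\dots,e_p$ be the standard basis of $\mathbb R^{p+1}$, and set
$$K=O(p+1)\times O(q),\qquad \mathfrak p=\operatorname{Hom}(\mathbb R^{p+1},\mathbb R^q).$$
An element $k=(k_1,k_2)$ of $K$ acts isometrically on $\mathfrak p$ by $k\cdot X=k_2Xk_1^{-1}$. The *tangential symmetric space* of $O(p+1,q)/O(p,q)$ is $G_\theta/H_\theta$, where $G_\theta=K\ltimes\mathfrak p$ has the product $(k,X)(k',X')=(kk',X+k\cdot X')$, and
$$H_\theta=\{(k,X):k_1e_0=e_0,\ Xe_0=0\}.$$
The formula
$$(k,X)(v,y)=(k_1v,\ k_2y+Xk_1v)$$
defines a transitive action of $G_\theta$ on $S^p\times\mathbb R^q$, and $H_\theta$ is the stabilizer of $(e_0,0)$. We therefore identify $G_\theta/H_\theta$ with $S^p\times\mathbb R^q$. This space is compact for $q=0$, so we assume $q\ge1$ from now on.

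### 2.2 Strategy of proof

Theorem 1.1.1 is contained in the next proposition.

**Proposition 2.2.1.** *The following conditions on $(p,q)$ are equivalent.*

(i) *$G_\theta/H_\theta$ has a compact Clifford–Klein form.*

(ii) *There is a linear map $A:\mathbb R^{p+1}\to M(q,\mathbb R)$ such that $|A(v)y|\ge|v||y|$ for all $v$ and $y$.*

(iii) *$p<\rho(q)$.*

We shall use the classical composition theorem.

**Fact 2.2.2** (Hurwitz [Hu23], Radon [Ra22]). *Let $n,m\ge1$. A linear map $J:\mathbb R^n\to M(m,\mathbb R)$ satisfying $|J(v)y|=|v||y|$ for all $v$ and $y$ exists if and only if $n\le\rho(m)$.*

It gives (iii) $\Rightarrow$ (ii) at once. The implication (i) $\Rightarrow$ (ii) is proved in Section 2.3, and (ii) $\Rightarrow$ (iii) in Section 3. The remaining one is the construction of [KY05].

*Proof of* (ii) $\Rightarrow$ (i). For $w\in\mathbb R^q$ define $X_w\in\mathfrak p$ by $X_wv=A(v)w$. The map $w\mapsto X_w$ is linear and injective, so $\Gamma=\{(1,X_w):w\in\mathbb Z^q\}$ is a discrete subgroup of $G_\theta$. The diffeomorphism $(v,y)\mapsto(v,A(v)y)$ of $S^p\times\mathbb R^q$ carries the translation action of $\mathbb Z^q$ on the second factor to the action of $\Gamma$. Hence $\Gamma$ acts freely and properly discontinuously, with quotient $S^p\times(\mathbb R^q/\mathbb Z^q)$. ∎

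### 2.3 Reduction to linear algebra

Suppose that $\Gamma\subset G_\theta$ acts properly discontinuously and cocompactly on $S^p\times\mathbb R^q$. Write $\gamma=(k_\gamma,X_\gamma)$. The compact set $U_R=S^p\times\{|y|\le R\}$ has translates
$$\gamma U_R=\{(v,y):|y-X_\gamma v|\le R\}.$$
By cocompactness we may fix $R$ so that these translates cover $S^p\times\mathbb R^q$.

**Lemma 2.3.1.** *There is $C>0$ such that, for all $\gamma,\gamma'\in\Gamma$ and $v\in S^p$,*
$$\|X_\gamma-X_{\gamma'}\|\le C\bigl(|(X_\gamma-X_{\gamma'})v|+1\bigr).$$

*Proof.* Only finitely many $\delta\in\Gamma$ satisfy $\delta U_{R+1}\cap U_{R+1}\ne\emptyset$. Let $C>0$ bound $\|X_\delta\|$ for these $\delta$. The group law gives $\|X_\gamma-X_{\gamma'}\|=\|X_{\gamma^{-1}\gamma'}\|$. Thus $\|X_\gamma-X_{\gamma'}\|\le C$ whenever $\gamma U_{R+1}$ meets $\gamma'U_{R+1}$.

In general, divide the segment from $X_\gamma v$ to $X_{\gamma'}v$ by points $y_0,\dots,y_m$ into $m\le|(X_\gamma-X_{\gamma'})v|+1$ steps of length at most $1$. Choose $\gamma_i\in\Gamma$ with $(v,y_i)\in\gamma_iU_R$, taking $\gamma_0=\gamma$ and $\gamma_m=\gamma'$. Then $(v,y_i)$ lies in both $\gamma_iU_{R+1}$ and $\gamma_{i+1}U_{R+1}$. Hence $\|X_\gamma-X_{\gamma'}\|\le Cm$. ∎

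*Proof of* (i) $\Rightarrow$ (ii). For each $y\in\mathbb R^q$ choose $\gamma$ with $(e_0,y)\in\gamma U_R$, and put $\varphi(y)=X_\gamma$. We take $\varphi(0)=0$. For $m=1,2,\dots$, the maps $\varphi_m(y)=\varphi(my)/m$ satisfy
$$|\varphi_m(y)e_0-y|\le\frac Rm,\qquad
\|\varphi_m(y)-\varphi_m(y')\|\le C\Bigl(\bigl|(\varphi_m(y)-\varphi_m(y'))v\bigr|+\frac1m\Bigr)$$
for every $v\in S^p$. Taking $v=e_0$ gives
$$\|\varphi_m(y)-\varphi_m(y')\|\le C\Bigl(|y-y'|+\frac{2R+1}{m}\Bigr).$$
Since $\varphi_m(0)=0$, a diagonal argument yields a subsequence that converges at every point of $\mathbb Q^q$. By the same inequality it converges everywhere, to a Lipschitz map $\psi:\mathbb R^q\to\mathfrak p$ with
$$\psi(y)e_0=y,\qquad\|\psi(y)-\psi(y')\|\le C\,\bigl|(\psi(y)-\psi(y'))v\bigr|\quad(v\in S^p).$$

By Rademacher's theorem, a Lipschitz map between Euclidean spaces is differentiable almost everywhere. Let $T:\mathbb R^q\to\mathfrak p$ be the derivative of $\psi$ at one such point. Passing to the limit in difference quotients, we obtain
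$$|y|=|T(y)e_0|\le\|T(y)\|\le C\,|T(y)v|\qquad(v\in S^p).$$
So $A(v)y:=C\,T(y)v$ satisfies (ii). ∎

## 3 The Hurwitz–Radon bound

This section proves (ii) $\Rightarrow$ (iii) in Proposition 2.2.1.

### 3.1 Passing to an odd multiple

The inequality in (ii) can be made an equality, at the cost of multiplying $q$ by an odd number.

**Theorem 3.1.1.** *Let $n,q\ge1$, and let $A:\mathbb R^n\to M(q,\mathbb R)$ be linear with $|A(v)y|\ge|v||y|$ for all $v$ and $y$. Then there are an odd positive integer $r$ and a linear map $J:\mathbb R^n\to M(qr,\mathbb R)$ with $|J(v)w|=|v||w|$ for all $v$ and $w$.*

Fact 2.2.2 then gives $n\le\rho(qr)=\rho(q)$. With $n=p+1$ this is (iii), so Theorem 1.1.1 will follow.

To prove Theorem 3.1.1, we join two symmetric matrices by a path of invertible symmetric matrices. The first commutes with $n+1$ anticommuting involutions. The second does not involve $A$, and its positive eigenvalues can be counted.

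### 3.2 Definitions and lemmas

We work on the tensor product of three Euclidean spaces $V$, $\Lambda$ and $F$. Operators on different factors commute, and we omit the sign $\otimes$ between them.

**The space $V$.** On $V=\mathbb R^q\oplus\mathbb R^q$, set
$$M(v)=\sum_{j=1}^nv_jM_j=\begin{pmatrix}0&{}^tA(v)\\A(v)&0\end{pmatrix},\qquad
\tau=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
Then $\tau$ anticommutes with each $M_j$. Moreover $M(v)^2\ge|v|^2$, because a square matrix and its transpose have the same singular values.

**The space $\Lambda$.** Let $\Lambda$ be the exterior algebra of $\mathbb R^n$, with its usual orthonormal basis $f_I$ $(I\subset\{1,\dots,n\})$. Let $\varepsilon_j$ be exterior multiplication by the $j$-th basis vector, and set
$$b_j=\varepsilon_j+{}^t\varepsilon_j,\qquad c_j=\varepsilon_j-{}^t\varepsilon_j,\qquad\omega=(-1)^{\deg}.$$
These $2n+1$ operators anticommute pairwise. The $b_j$ and $\omega$ are symmetric with square $1$. The $c_j$ are skew-symmetric with square $-1$.

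**The space $F$.** Let $N$ be a positive even integer. Let $F$ have an orthonormal basis $u_k$ indexed by $k\in\{0,\dots,N\}^n$. Write $s(k)=k_1+\dots+k_n$, and let $k-1_j$ denote $k$ with its $j$-th entry lowered by one. Define
$$a_ju_k=\sqrt{k_j(N+1-k_j)}\;u_{k-1_j},\qquad Pu_k=(-1)^{s(k)}u_k,\qquad Zu_k=(2s(k)-N)u_k,$$
$$x_j=a_j+{}^ta_j,\qquad y_j=a_j-{}^ta_j.$$
Here $a_j$ is the lowering operator of the $(N+1)$-dimensional representation of $\mathfrak{sl}_2$, acting on the $j$-th index, and $a_ju_k=0$ if $k_j=0$. Operators on $F$ with different indices $j$ commute. The involution $P$ anticommutes with every $x_j$ and $y_j$, and commutes with $Z$. Also $\|a_j\|\le N$, and
$${}^ta_ja_j\,u_k=k_j(N+1-k_j)\,u_k,\qquad a_j{}^ta_j\,u_k=(k_j+1)(N-k_j)\,u_k.\tag{3.2.1}$$

For $0\le t\le\pi/2$, define a symmetric operator on $V\otimes\Lambda\otimes F$ by
$$D_t=\sum_{j=1}^n\bigl((\cos t)M_j\omega+(\sin t)b_j\bigr)x_j+\sum_{j=1}^nc_jy_j+PZ.$$
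At the endpoint we have $D_{\pi/2}=1_V\otimes B$, where $B$ is the operator on $\Lambda\otimes F$ given by
$$B=Q+PZ,\qquad Q=\sum_j(b_jx_j+c_jy_j)=2\sum_j(\varepsilon_ja_j+{}^t\varepsilon_j{}^ta_j).$$

Two lemmas are needed. Eigenvalues are always counted with multiplicity.

**Lemma 3.2.1.** *There is a constant $C$, independent of $t$ and $N$, such that $D_t^2\ge N^2-CN$.*

**Lemma 3.2.2.** *For large even $N$, the number of positive eigenvalues of $B$ is odd.*

We first deduce the theorem from them.

*Proof of Theorem 3.1.1.* Take $N$ even and large, and let $r$ be the number of positive eigenvalues of $B$. It is odd by Lemma 3.2.2. Every $D_t$ is invertible by Lemma 3.2.1, so the number of its positive eigenvalues does not depend on $t$. At $t=\pi/2$ this number is $2qr$. Hence the sum $W$ of the positive eigenspaces of
$$D_0=\sum_jM_j\omega\,x_j+\sum_jc_jy_j+PZ$$
has dimension $2qr$.

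Consider the pairwise anticommuting symmetric involutions
$$T_0=\tau\omega P,\qquad T_i=b_iP\quad(1\le i\le n).$$
Each of $\tau\omega$ and $b_i$ anticommutes with all $M_j\omega$ and all $c_j$, while $P$ anticommutes with all $x_j$ and all $y_j$. Therefore $T_0,\dots,T_n$ commute with $D_0$, and so they preserve $W$.

Let $W_\pm$ be the $\pm1$-eigenspaces of $T_0$ in $W$. For $v\in\mathbb R^n$, the symmetric operator $J(v)=\sum_{i=1}^nv_iT_i$ exchanges $W_+$ and $W_-$, and its square is $|v|^2$. Thus $\dim W_+=\dim W_-=qr$, and $J(v):W_+\to W_-$ satisfies $|J(v)w|=|v||w|$. It remains only to choose orthonormal bases of $W_+$ and $W_-$. ∎

### 3.3 Proof of Lemma 3.2.1

Put $\Phi_j=(\cos t)M_j\omega+(\sin t)b_j$, and write $D_t=S_1+S_2+PZ$ with $S_1=\sum_j\Phi_jx_j$ and $S_2=\sum_jc_jy_j$.

**Step 1: the squares.** The $x_j$ are commuting symmetric operators. On a joint eigenspace with eigenvalues $v=(v_1,\dots,v_n)$, the operator $S_1$ acts as $\sum_jv_j\Phi_j$. Since $\omega$ anticommutes with the $b_j$,
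$$\Bigl(\sum_jv_j\Phi_j\Bigr)^2=(\cos t)^2M(v)^2+(\sin t)^2|v|^2\ge|v|^2.$$
Hence $S_1^2\ge\sum_jx_j^2$. We also have $S_2^2=-\sum_jy_j^2$ and $(PZ)^2=Z^2$.

Now $x_j^2-y_j^2=2(a_j{}^ta_j+{}^ta_ja_j)$. By (3.2.1), the operator $\sum_j(x_j^2-y_j^2)+Z^2$ multiplies $u_k$ by
$$\sum_j\bigl(4k_j(N-k_j)+2N\bigr)+(2s(k)-N)^2=N^2+2nN+4\Bigl(s(k)^2-\sum_jk_j^2\Bigr)\ge N^2.$$
Therefore $S_1^2+S_2^2+(PZ)^2\ge N^2$.

**Step 2: the cross terms.** Every $\Phi_j$ anticommutes with every $c_i$, and $P$ anticommutes with $S_1$ and $S_2$. It follows that
$$S_1S_2+S_2S_1=\sum_j\Phi_jc_j\,[x_j,y_j],\qquad S_iPZ+PZS_i=P\,[Z,S_i]\quad(i=1,2).$$
From (3.2.1) and $[Z,a_j]=-2a_j$ we get
$$[x_j,y_j]u_k=2(2k_j-N)u_k,\qquad[Z,x_j]=-2y_j,\qquad[Z,y_j]=-2x_j.$$
These commutators have norm at most $4N$, and $\|\Phi_j\|\le\|M_j\|+1$. So the sum of the cross terms has norm at most $CN$, with $C$ depending only on $A$. Together with Step 1, this proves the lemma. ∎

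### 3.4 Proof of Lemma 3.2.2

Set $Z'=Z+2\deg$ and $B'=Q+PZ'$. Then $\|B'-B\|\le2n$, whereas $B^2>4n^2$ for large $N$ by Lemma 3.2.1. The segment from $B$ to $B'$ therefore consists of invertible symmetric operators, and it suffices to count the positive eigenvalues of $B'$.

The operator $Q$ preserves the total degree $\deg+\,s(k)$, so it commutes with $Z'$. Hence $PZ'$ anticommutes with $Q$, and $B'$ preserves both $\operatorname{Ker}Q$ and its orthogonal complement.

**On $\operatorname{Ker}Q$.** The $n$ summands of $Q$ anticommute pairwise, so
$$Q^2=4\sum_j\bigl(\varepsilon_j{}^t\varepsilon_j\;a_j{}^ta_j+{}^t\varepsilon_j\varepsilon_j\;{}^ta_ja_j\bigr).$$
By (3.2.1), $Q^2$ multiplies $f_I\otimes u_k$ by
$$4\sum_{j\in I}(k_j+1)(N-k_j)+4\sum_{j\notin I}k_j(N+1-k_j).$$
This vanishes exactly when $k_j=N$ for $j\in I$ and $k_j=0$ for $j\notin I$. So $\operatorname{Ker}Q$ has one basis vector for each of the $2^n$ subsets $I$. On this vector $P=1$, because $N$ is even, and $B'$ acts by $2(N+1)\,\#I-N$. This is positive unless $I=\emptyset$. The kernel thus contributes $2^n-1$ positive eigenvalues.

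**On $(\operatorname{Ker}Q)^\perp$.** Here $(Q+\lambda PZ')^2=Q^2+\lambda^2Z'^2>0$ for all real $\lambda$, so $B'$ has as many positive eigenvalues as $Q$. Since $PQP=-Q$, that number is half the dimension, namely $2^{n-1}\bigl((N+1)^n-1\bigr)$. It is even because $N$ is even.

The total is odd. ∎

This completes the proof of Theorem 3.1.1, and with it that of Theorem 1.1.1.

**Remark 3.4.1.** If $A$ is linear and $A(v)$ is invertible for all $v\ne0$, then by compactness of spheres a scalar multiple of $A$ satisfies the hypothesis of Theorem 3.1.1. We have thus recovered the bound $n\le\rho(q)$ of [ALP65]. For $n=q$ it says that a finite-dimensional real division algebra has dimension $1$, $2$, $4$ or $8$. Linearity is used in the argument, and we do not claim a proof of Adams' theorem on continuous vector fields.

## 4 Space form problem

This section proves Theorems 1.1.2 and 1.1.3 by a single construction. As in [Ko89] and [KY05], we take a cocompact lattice in a connected group that acts properly and cocompactly.

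### 4.1 Construction of compact Clifford–Klein forms

We use the following standard results.

**Fact 4.1.1.** *Let $\mathfrak l\subset\mathfrak{gl}(m,\mathbb R)$ be a semisimple Lie subalgebra stable under transposition, and let $L$ be the corresponding connected group.*

1) (Cartan decomposition; see [Kn02, Chapters VI and VII].) *The group $L$ is closed, and each of its elements has the form $e^Xk$ with $X\in\mathfrak l$ symmetric and $k\in L\cap O(m)$.*

2) (Borel [Bo63], Selberg [Se60].) *The group $L$ has a torsion-free cocompact discrete subgroup.*

Let $d\in\{2,4,8\}$, so that $\rho(d)=d$, and let $e_0,\dots,e_{d-1}$ be the standard basis of $\mathbb R^d$. Take $J:\mathbb R^d\to M(d,\mathbb R)$ as in Fact 2.2.2. Replacing $J$ by $J(e_0)^{-1}J$, we may assume $J(e_0)=1$. On $\mathbb R^d\oplus\mathbb R^d$ define symmetric matrices
$$\sigma(u)=\begin{pmatrix}0&{}^tJ(u)\\J(u)&0\end{pmatrix},\qquad\tau=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
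They satisfy $\sigma(u)\sigma(u')+\sigma(u')\sigma(u)=2\langle u,u'\rangle$, and consequently
$$[[\sigma(u),\sigma(u')],\sigma(w)]=4\langle u',w\rangle\sigma(u)-4\langle u,w\rangle\sigma(u').$$
For a nonzero subspace $E\subset\mathbb R^d$, these relations show that $\mathfrak l=\sigma(E)\oplus[\sigma(E),\sigma(E)]$ is a Lie algebra isomorphic to $\mathfrak{so}(1,\dim E)$. It is stable under transposition, with symmetric part $\sigma(E)$. Let $L$ be the corresponding connected group. The conclusions of Fact 4.1.1 hold for $L$: if $\dim E\ge2$ then $\mathfrak l$ is semisimple, and if $\dim E=1$ then $L=e^{\sigma(E)}\simeq\mathbb R$.

Set
$$\mathcal M_E=\{(x,y)\in\mathbb R^d\oplus\mathbb R^d:\ |x|^2-|y|^2=1,\ \ \langle J(w)x,y\rangle=0\text{ for all }w\perp E\}.$$
This set is defined by the quadratic forms of the matrices $\tau$ and $\sigma(w)$, $w\perp E$. For $u\in E$, the matrix $\sigma(u)$ anticommutes with all of them, so $e^{\sigma(u)}$ preserves these forms. Hence $L$ acts on $\mathcal M_E$.

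**Proposition 4.1.2.** *The action of $L$ on $\mathcal M_E$ is proper and cocompact. Any torsion-free cocompact discrete subgroup $\Gamma$ of $L$ acts freely, properly discontinuously and cocompactly on $\mathcal M_E$.*

*Proof.* Let $S=S^{d-1}\times\{0\}\subset\mathcal M_E$, and consider the map
$$\pi:L\times S\to\mathcal M_E,\qquad(g,z)\mapsto gz.$$
It is equivariant for the action of $L$ on the first factor. For $t\ge0$ and unit vectors $u\in E$, $v\in\mathbb R^d$, the identity $\sigma(u)^2=1$ gives
$$e^{t\sigma(u)}(v,0)=\bigl((\cosh t)v,\ (\sinh t)J(u)v\bigr).\tag{4.1.1}$$

The map $\pi$ is onto. Indeed, let $(x,y)\in\mathcal M_E$ and $v=x/|x|$. The map $w\mapsto J(w)v$ is an isometry of $\mathbb R^d$, and $y$ is orthogonal to the image of $E^\perp$. So $y=(\sinh t)J(u)v$ for some $t\ge0$ and some unit vector $u\in E$. Then $|x|=\cosh t$, and (4.1.1) applies.

The map $\pi$ is proper. Indeed, write $g=e^{t\sigma(u)}k$ with $k\in L\cap O(2d)$. The element $k$ preserves both $|x|^2+|y|^2$ and $|x|^2-|y|^2$, so it preserves $S$. By (4.1.1), $|gz|^2=\cosh2t$ for $z\in S$. A bound on $|gz|$ therefore confines $g$ to a compact set.

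Both $L$ and $\Gamma$ act properly and cocompactly on $L\times S$, and these properties pass to $\mathcal M_E$ through the proper equivariant surjection $\pi$. The stabilizers in $\Gamma$ are then finite, hence trivial. ∎

### 4.2 Proof of Theorems 1.1.2 and 1.1.3

*Proof of Theorem 1.1.2.* Take $d=8$ and $E=\mathbb R^8$. Then $L\subset O(8,8)$, and $\mathcal M_E$ is the quadric $|x|^2-|y|^2=1$. This quadric is $O(8,8)/O(7,8)$, a complete pseudo-Riemannian manifold of signature $(7,8)$ and constant curvature $+1$. Now apply Proposition 4.1.2. ∎

*Proof of Theorem 1.1.3.* Take $d=n+1$ and $E=e_0^\perp$, and identify $(x,y)$ with $z=x+iy\in\mathbb C^d$. The equations of $\mathcal M_E$ are $|x|^2-|y|^2=1$ and $\langle x,y\rangle=0$, that is, $\sum_jz_j^2=1$. For $u\in E$, the anticommutation of $\sigma(u)$ and $\sigma(e_0)$ says that $J(u)$ is skew-symmetric. So $\sigma(u)$ acts on $\mathbb C^d$ as $iJ(u)\in\mathfrak{so}(d,\mathbb C)$. Thus $L\subset SO(d,\mathbb C)$, and Proposition 4.1.2 applies again. ∎

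**Remark 4.2.1.** In [KY05, Theorem 4.2.1], the spaces $O(8,\mathbb C)/O(7,\mathbb C)$ and $O(8,8)/O(7,8)$ are the last two members of a family of triples $(G,H,Spin(1,m))$, $1\le m\le8$. The other members are obtained as follows.

1) For $m=6$, take $d=8$ and $E=\{e_0,e_1\}^\perp$. Then $\mathcal M_E$ is the subset $z^*J(e_1)z=0$ of the complex sphere, and $L$ lies in
$$O^*(8)=\{g\in O(8,\mathbb C):g^*J(e_1)g=J(e_1)\}.$$
The real matrices in $O^*(8)$ form a group $U(4)$, which is transitive on $S$. Since $\mathcal M_E=LS$, we get $\mathcal M_E=O^*(8)/O^*(6)$.

2) For $m\le5$, the identity component $L$ of $Spin(1,m)$ is $\mathbb R_{>0}$, $SL(2,\mathbb R)$, $SL(2,\mathbb C)$, $Sp(1,1)$ or $SL(2,\mathbb H)$. For $m\le4$ it is the identity component of $G$, and $H$ is compact. For $m=5$ it acts transitively on $GL(2,\mathbb H)/GL(1,\mathbb H)$ with stabilizer $Sp(1)$.

In every case $L$ acts properly and cocompactly on $G/H$. Equivalently, $L\times H$ acts properly and cocompactly on $G$. So a torsion-free cocompact lattice of $H$ gives a compact Clifford–Klein form of $G/L$ as well.
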